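\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{natbib}

\newtheorem{Assumption}{Assumption}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{example}{Example}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\pN}{\mathsf{N}}
\newcommand{\md}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ran}{ran}
\allowdisplaybreaks

\title{\bf Missing points in perturbed lattices:\\ the Peres--Sly conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Randomly perturbed lattices are basic models for point patterns with long-range order. Such a pattern is called rigid if the points outside a ball determine the number of points inside it, and deletion singular if the removal of one point can be detected without error. Peres and Sly conjectured that these properties are equivalent for all independent and identically distributed perturbations, and in particular that their two critical noise levels for Gaussian perturbations coincide. We prove the conjecture. The equivalence holds for every locally finite process of independent points, with no condition on moments, densities or geometry. The proof combines limits of likelihood ratios with a concavity property of the likelihood in the number of missing points. We then locate the Gaussian transition in high dimensions, showing that the critical standard deviation satisfies $\sigma_c^{-2}=8\log(2d/\log 2)+o(1)$. As an application, we find the tail exponent below which a perturbed lattice is never rigid, however small the scale of the noise.
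\end{abstract}

\section{Introduction}

Point patterns that are much more regular than a Poisson process occur in crystals, Coulomb systems, spectra of random matrices and sampling designs. The simplest model for them is the perturbed lattice
\begin{equation}\label{eq:model}
\Pi=\sum_{x\in\bbZ^d}\delta_{x+Y_x},
\end{equation}
where the $Y_x$ are independent copies of a random vector $Y$ in $\bbR^d$. The positions $x+Y_x$ are observed, but their labels $x$ are not.

A basic question is whether one can tell from such data that points are missing. It has been formalized in two ways. The process is \emph{rigid} if the configuration outside any ball determines the number of points inside it \citep{GP17}; see \citet{GL17} for a survey. It is \emph{deletion singular} if removing one point always produces a law that is singular to the original one. At the other extreme it is \emph{deletion tolerant}, which means that the new law is always absolutely continuous with respect to the original \citep{HS13}. For Gaussian perturbations $Y\sim\pN(0,\sigma^2I)$, the work of \citet{HS13} gives rigidity for all $\sigma$ when $d\le2$. \citet{PS14} discovered a phase transition when $d\ge3$. They showed that there are two critical values
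\[
0<\sigma_r(d)\le\sigma_c(d)<\infty,
\]
where $\sigma_r$ separates rigidity from non-rigidity and $\sigma_c$ separates deletion singularity from deletion tolerance. They conjectured that $\sigma_r=\sigma_c$ and, more generally, that for every law of $Y$ the process \eqref{eq:model} is rigid if and only if it is deletion singular.\footnote{The abstract of \citet{PS14} mentions a single threshold. Their theorem has two, and the equality is stated as a conjecture.} We are not aware of an earlier proof of either statement.

The difficulty is that rigidity requires us to count any finite number of missing points. It could be that one missing point is always noticed while two missing points are not. This does happen for closely related processes. \citet{PS14} place two points at each site, give them a large common displacement and small individual ones, and obtain a process that is deletion singular but not rigid.

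Our approach resembles the analysis of spatial regression by \citet{BW24}. They determine the infill limit of an estimated regression coefficient in two steps. First, as the observations accumulate, each likelihood ratio has a degenerate or a non-degenerate limit, according to whether a difference of means lies outside or inside the Cameron--Martin space. Second, concavity of the log-likelihood carries degeneracy at one value of the coefficient to all values further from the limit. Our argument has a similar shape, with the number of missing points in place of the coefficient. The model is no longer a Gaussian shift, since the likelihood is a sum over all assignments of labels to points. The main step is to show that this sum still has enough concavity.

This proves the conjecture, for a much larger class of processes than \eqref{eq:model}. With a single transition established, we also determine where it occurs when $d$ is large. Here the Cameron--Martin formula enters directly, through shifts of the mean along random paths.

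Section~\ref{sec:main} contains the setup and the main results, first for independent points in general and then for Gaussian perturbations. Section~\ref{sec:app} applies them to heavy-tailed perturbations. Section~\ref{sec:discussion} compares the arguments with earlier work and lists what remains open. The proofs are collected in the appendix.

\section{Theoretical setup and main results}\label{sec:main}

We first treat arbitrary independent points, where the lattice plays no role. We then turn to Gaussian perturbations, for which the transition can be located.

\subsection{General results}

A configuration is a locally finite counting measure on $\bbR^d$; multiple points are allowed. We write $\xi|_W$ for the restriction of a configuration $\xi$ to a set $W$, and we make one assumption.

\begin{Assumption}\label{ass:1}
The set $I$ is countable, the random points $X_i\in\bbR^d$, $i\in I$, are independent with laws $\mu_i$, and $\sum_{i\in I}\mu_i(W)<\infty$ for every bounded Borel set $W$.
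\end{Assumption}

By the Borel--Cantelli lemmas, the last condition says exactly that $\Pi=\sum_{i\in I}\delta_{X_i}$ is almost surely locally finite. For a finite set $S\subset I$, let
\[
\Pi_S=\sum_{i\in I\setminus S}\delta_{X_i},
\]
and let $P_S$ be its law. We abbreviate $P=P_\emptyset$ and $P_i=P_{\{i\}}$.

The process $\Pi$ is rigid if for every ball $B$ there is a measurable function $N_B$ with $N_B(\Pi|_{B^c})=\Pi(B)$ almost surely. A $\Pi$-point is a random point $\zeta$ that is almost surely an atom of $\Pi$. The process is deletion singular if the law of $\Pi-\delta_\zeta$ is singular to $P$ for every $\Pi$-point $\zeta$. It is deletion tolerant if this law is always absolutely continuous with respect to $P$. It is insertion tolerant if the law of $\Pi+\delta_U$ is absolutely continuous with respect to $P$ whenever $U$ is independent of $\Pi$ and uniform on a set of finite positive volume.

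The following theorem is the central result.

\begin{Theorem}\label{thm:main}
Under Assumption~\ref{ass:1}, the following are equivalent:
\begin{enumerate}[(i)]
\item $\Pi$ is rigid;
\item $\Pi$ is deletion singular;
\item $P_i\perp P$ for every $i\in I$;
\item $P_S\perp P_T$ for all finite $S,T\subset I$ with $|S|\ne|T|$.
\end{enumerate}
If they hold, there is a single measurable function that almost surely returns the number of deleted points, however these finitely many points are chosen.
\end{Theorem}

The substance of the theorem is that (iii) implies (iv). To state the inequality behind this, fix a bounded Borel window $W$. Let $\lambda=\sum_i\mu_i|_W$, let $p_i$ be the density of $\mu_i|_W$ with respect to $\lambda$, and let $o_i=\mu_i(W^c)$. The likelihood of observing the points $y_1,\dots,y_n$ in $W$, when the labels in $S$ have been deleted, is
\begin{equation}\label{eq:lik}
Z_S(y_1,\dots,y_n)=\sum_{\tau}\ \prod_{a=1}^np_{\tau(a)}(y_a)\prod_{i\notin S\cup\ran\tau}o_i ,
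\end{equation}
where $\tau$ runs over the injections from $\{1,\dots,n\}$ to $I\setminus S$. More precisely, $Z_S$ is the density of $\Pi_S|_W$ with respect to the image of $\sum_{n\ge0}\lambda^{\otimes n}/n!$ in the space of configurations. This follows by summing over the set of labels whose points fall in $W$.

\begin{Proposition}\label{prop:exchange}
If $S,T\subset I$ are finite and $|S|>|T|$, then
\begin{equation}\label{eq:exchange}
(|S|-|T|)\,Z_SZ_T\le\sum_{i\in S\setminus T}Z_{S\setminus\{i\}}\,Z_{T\cup\{i\}} .
\end{equation}
\end{Proposition}

The first nontrivial case is $Z_\emptyset Z_{\{i,j\}}\le Z_{\{i\}}Z_{\{j\}}$, which is a form of log-concavity in the number of missing points. What matters is that \eqref{eq:exchange} holds for every data set, with constants that do not depend on the window.

The model \eqref{eq:model} satisfies Assumption~\ref{ass:1} for every law of $Y$, because $\sum_x\bbP(x+Y\in W)=\bbE|\bbZ^d\cap(W-Y)|<\infty$. By translation invariance, it is enough to check (iii) at the origin. We therefore obtain the general form of the conjecture.

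\begin{Corollary}\label{cor:conj}
For every $d\ge1$ and every law of $Y$, the perturbed lattice \eqref{eq:model} is rigid if and only if it is deletion singular, and this holds if and only if $P_0\perp P$.
\end{Corollary}

For positive densities, the theorem combines with a zero--one law of \citet{PS14} to give a dichotomy like that of Feldman and H\'ajek.

\begin{Corollary}\label{cor:dich}
Suppose that Assumption~\ref{ass:1} holds and that each $\mu_i$ has an almost everywhere positive Lebesgue density. If $\Pi$ is not rigid, then all the laws $P_S$ are equivalent, and $\Pi$ is both deletion tolerant and insertion tolerant.
\end{Corollary}

Corollary~\ref{cor:conj} reduces rigidity to a test between two hypotheses, and this gives an explicit criterion. Let $\rho(v)$ be the Hellinger affinity between the laws of $Y$ and $Y+v$. If $Y$ has a density $p$, then $\rho(v)=\int\sqrt{p(y)p(y-v)}\md y$.

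\begin{Proposition}\label{prop:hell}
The perturbed lattice \eqref{eq:model} is rigid if $\sum_{v\in\bbZ^d\setminus\{0\}}\rho(v)<1$.
\end{Proposition}

\subsection{Gaussian perturbations}

We now take $Y\sim\pN(0,\sigma^2I)$ and define $\sigma_c(d)$ as the infimum of those $\sigma$ for which $P_0$ and $P$ are not singular. We use the result of \citet{PS14} that $\sigma_c(d)<\infty$ for $d\ge3$ only to know that both phases occur in each such dimension.

\begin{Corollary}\label{cor:gauss}
The Gaussian perturbed lattice is rigid for $\sigma<\sigma_c(d)$. For $\sigma>\sigma_c(d)$ it is deletion tolerant, insertion tolerant and not rigid. In particular, $\sigma_r(d)=\sigma_c(d)$ for all $d\ge3$.
\end{Corollary}

A deletion can be viewed as a shift of the mean. Take an infinite self-avoiding sequence of sites $0=x_0,x_1,x_2,\dots$, and move the mean of the point with label $x_n$ to $x_{n+1}$ for every $n$. The resulting configuration has law $P_0$. The shift is not square summable, so it lies outside the Cameron--Martin space of $(Y_x)$ and would be detected if the path and the labels were known. The transition occurs when there are enough paths to hide it.

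Put $q=e^{-1/(8\sigma^2)}$. Then $\rho(v)=q^{|v|^2}$, and Proposition~\ref{prop:hell} gives rigidity whenever
\begin{equation}\label{eq:theta}
\Big(\sum_{n\in\bbZ}q^{n^2}\Big)^d<2 .
\end{equation}
This condition turns out to be asymptotically sharp, including its constant.

\begin{Theorem}\label{thm:highd}
As $d\to\infty$, we have $2d\,e^{-1/(8\sigma_c(d)^2)}\to\log2$. Equivalently,
\[
\frac1{\sigma_c(d)^2}=8\log\frac{2d}{\log2}+o(1).
\]
\end{Theorem}

A count of nearest-neighbour paths would suggest the limit $1$ instead of $\log 2$. However, when $q$ is of order $1/d$, the steps that change $k$ coordinates contribute about $(2dq)^k/k!$ to $\sum_v\rho(v)$. Steps of every order $k$ therefore matter, and the critical equation is $e^{2dq}-1=1$.

\section{An application to heavy-tailed perturbations}\label{sec:app}

For Gaussian noise, a small enough scale always produces rigidity. For noise with polynomial tails, this depends on how the tail exponent compares with the dimension.

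\begin{Proposition}\label{prop:tails}
Suppose that $Y$ has a Lebesgue density $p$, and let $\Pi^{(\varepsilon)}$ be the lattice perturbed by independent copies of $\varepsilon Y$.
\begin{enumerate}[(i)]
\item If $p(y)\le C(1+|y|)^{-d-\alpha}$ for some $\alpha>d$, then $\Pi^{(\varepsilon)}$ is rigid for all sufficiently small $\varepsilon>0$.
\item If $p(y)\ge c|y|^{-d-\alpha}$ for all large $|y|$, where $c>0$ and $0<\alpha<d$, then $\Pi^{(\varepsilon)}$ is not rigid for any $\varepsilon>0$.
\end{enumerate}
\end{Proposition}

\begin{example}
An isotropic $\alpha$-stable law with $\alpha<2$ has a positive density that is comparable to $|y|^{-d-\alpha}$ at infinity. For $d=1$, \citet{PS14} proved tolerance when $\alpha<1$ and rigidity when $\alpha\ge1$. For $d\ge2$, Proposition~\ref{prop:tails} and Corollary~\ref{cor:dich} give deletion and insertion tolerance for every $\alpha<2$ and at every scale.
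\end{example}

\section{Discussion}\label{sec:discussion}

We have shown that, for independent points, detecting one missing point and counting any finite number of missing points are the same problem. Independence is what gives the likelihood the form \eqref{eq:lik}. The two-point example of \citet{PS14} shows that it cannot simply be dropped.

Several ingredients of the proofs have earlier sources. The plan of combining likelihood-ratio limits with concavity also appears in \citet{BW24}. The sum \eqref{eq:lik} is a monomer--dimer partition function. Exchanging two matchings along an alternating path is a classical device \citep{HL72,Kr96}, and the case $Z_\emptyset Z_{\{i,j\}}\le Z_{\{i\}}Z_{\{j\}}$ of \eqref{eq:exchange} is a Rayleigh inequality in the sense of \citet{BBL09}. Our contribution at this point is to apply such an inequality to the likelihood of an unlabelled process and to carry it to the infinite-volume limit.

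The representation of a deletion by an infinite path is central in \citet{PS14}. They prove tolerance by a second moment over the random paths of \citet{BPP98}, in the spirit of the trail detection problem of \citet{ACHZ08}. To reach the sharp constant, we compare $P$ and $P_0$ with a third law whose points lie halfway along the steps of the path, and we truncate its likelihood ratio. The intersection estimate for oriented walks goes back to \citet{CD83}, and the use of long blocks to recover the unoriented constant is in the spirit of \citet{Ke90}. A threshold expressed through the Hellinger affinity also governs recovery in planted matching on random graphs, as predicted by \citet{SSZ20} and proved by \citet{DWXY23}. Theorem~\ref{thm:highd} is a counterpart of that result for deletion from a lattice.

Two questions are left open. At $\sigma=\sigma_c(d)$ the process is either rigid or tolerant, by Corollary~\ref{cor:dich}, but we do not know which. Proposition~\ref{prop:tails} also does not cover the boundary exponent $\alpha=d$.

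\appendix
\section{Collected proofs}

We repeatedly use two elementary properties of Markov kernels. Applying the same kernel to two measures preserves absolute continuity. It also preserves non-singularity, since a nonzero common minorant is mapped to a nonzero common minorant. Throughout, $B_n$ is the ball of radius $n$ around the origin.

\subsection{General results}

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
Fix $y_1,\dots,y_n$. Let $\mathcal M_S$ be the set of injections in \eqref{eq:lik}, and let $w_S(\tau)\ge0$ be the term corresponding to $\tau$.

Take $(\tau,\tau')\in\mathcal M_S\times\mathcal M_T$ and $i\in S\setminus T$. Define a chain of labels by $i_0=i$ and the rule
\[
\text{if } i_r=\tau'(a_r)\text{ for some }a_r,\text{ then } i_{r+1}=\tau(a_r).
\]
Each label has at most one predecessor under this rule, because $\tau$ is injective. Labels in $S$ have none, because $\tau$ avoids $S$. Hence the chain never repeats a label, and chains with different starting labels are disjoint. The chain stops at a label $i_\ell\notin\ran\tau'$, where $0\le\ell\le n$.

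Call $i$ \emph{good} for $(\tau,\tau')$ if $i_\ell\notin T$. If $i$ is not good, then $\ell\ge1$, so $i_\ell\in\ran\tau$ and therefore $i_\ell\in T\setminus S$. Since the chains are disjoint, at least
\[
|S\setminus T|-|T\setminus S|=|S|-|T|
\]
of the labels in $S\setminus T$ are good.

For a good $i$, exchange the values of $\tau$ and $\tau'$ at $a_0,\dots,a_{\ell-1}$, and call the resulting maps $\tilde\tau$ and $\tilde\tau'$. Their ranges are
\[
\ran\tilde\tau=(\ran\tau\cup\{i\})\setminus\{i_\ell\},\qquad
\ran\tilde\tau'=(\ran\tau'\cup\{i_\ell\})\setminus\{i\},
\]
also when $\ell=0$. It follows that $\tilde\tau\in\mathcal M_{S\setminus\{i\}}$ and $\tilde\tau'\in\mathcal M_{T\cup\{i\}}$. Moreover,
\begin{align*}
(S\setminus\{i\})\cup\ran\tilde\tau&=(S\cup\ran\tau)\setminus\{i_\ell\},\\
(T\cup\{i\})\cup\ran\tilde\tau'&=(T\cup\ran\tau')\cup\{i_\ell\},
\end{align*}
where $i_\ell\in S\cup\ran\tau$ and $i_\ell\notin T\cup\ran\tau'$. Thus the factor $o_{i_\ell}$ moves from the second weight to the first, while the density factors are only exchanged between the two weights. Consequently,
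\[
w_S(\tau)\,w_T(\tau')=w_{S\setminus\{i\}}(\tilde\tau)\,w_{T\cup\{i\}}(\tilde\tau').
\]

For fixed $i$, the map $(\tau,\tau')\mapsto(\tilde\tau,\tilde\tau')$ is injective on the pairs for which $i$ is good. Indeed, $i_r=\tilde\tau(a_r)$ and $i_{r+1}=\tilde\tau'(a_r)$ for $r<\ell$, and $i_\ell\notin\ran\tilde\tau$. So the chain can be read off from the new pair, and the exchange can be undone. The total weight of the pairs for which $i$ is good is therefore at most $Z_{S\setminus\{i\}}Z_{T\cup\{i\}}$. Summing over $i\in S\setminus T$ counts each pair at least $|S|-|T|$ times, which proves \eqref{eq:exchange}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i), and define
\[
\Delta(\xi)=\limsup_{n\to\infty}\big\{N_{B_n}(\xi|_{B_n^c})-\xi(B_n)\big\}.
\]
Almost surely, $N_{B_n}(\Pi|_{B_n^c})=\Pi(B_n)$ for all $n$. On this event, let $\xi$ be obtained from $\Pi$ by deleting any $k\ge0$ points. These points lie in $B_n$ for all large $n$, so $\Delta(\xi)=k$. This proves (ii) and the last assertion of the theorem. Taking $\zeta=X_i$ shows that (ii) implies (iii).

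Next assume (iii), and suppose that $P_S$ and $P_T$ are not singular for some finite sets with $|S|>|T|$. Let $\nu=\sum_{U\subset S\cup T}P_U$, and let $g_U=\mathrm{d}P_U/\mathrm{d}\nu$ for $U\subset S\cup T$. Let $\mathcal F_n$ be the $\sigma$-field generated by the configuration in $B_n$, and write $Z^n_U$ for \eqref{eq:lik} with $W=B_n$. The density of $P_U$ with respect to $\nu$ on $\mathcal F_n$ is
\[
g_U^n=\frac{Z_U^n}{\sum_{U'\subset S\cup T}Z^n_{U'}} .
\]
The $\mathcal F_n$ increase and generate the $\sigma$-field of the configuration space. By martingale convergence, $g_U^n\to g_U$ $\nu$-almost everywhere. Both sides of \eqref{eq:exchange} are homogeneous of degree two, so the inequality holds for the $g_U^n$. In the limit,
\[
g_Sg_T\le\sum_{i\in S\setminus T}g_{S\setminus\{i\}}\,g_{T\cup\{i\}}\qquad\nu\text{-almost everywhere.}
\]
The left side is positive on a set of positive $\nu$-measure. Hence, for some $i\in S\setminus T$, both $g_T$ and $g_{T\cup\{i\}}$ are positive on a set of positive measure. That is, $P_T$ and $P_{T\cup\{i\}}$ are not singular. Now apply the kernel that adds independent points with laws $\mu_j$, $j\in T$. It maps these two laws to $P$ and $P_i$, which contradicts (iii). Thus (iv) holds.

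Finally, assume (iv). There are only countably many finite subsets of $I$. We can therefore choose disjoint measurable sets $A_0,A_1,\dots$ with $P_S(A_{|S|})=1$ for every finite $S$. Given a ball $B$, the set $\{i:X_i\in B\}$ is almost surely finite, and on the event that it equals $S$ we have $\Pi|_{B^c}=\Pi_S$. Hence $\Pi|_{B^c}\in A_{\Pi(B)}$ almost surely. The function equal to $k$ on $A_k$ serves as $N_B$, which proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dich}]
We first show that any two of the laws $P_S$ are equivalent or singular. For perturbed lattices this type of zero--one law is due to \citet{PS14}, and we include an argument for completeness. For a measurable set $A$ of configurations, put
\[
h_n(\xi)=\int_{(\bbR^d)^k}\one_A\big(\xi|_{B_n^c}+\delta_{y_1}+\dots+\delta_{y_k}\big)\md y,\qquad k=\xi(B_n).
\]
Let $A^*$ be the set of $\xi$ with $h_n(\xi)>0$ for infinitely many $n$. Moving finitely many points of $\xi$ does not change $h_n(\xi)$ for large $n$. So $\{\Pi_S\in A^*\}$ is a tail event, and it has probability zero or one.

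For finite $U\subset I\setminus S$, let
\[
H_U=\int\one_A\big(\Pi_{S\cup U}+\delta_{y_1}+\dots+\delta_{y_{|U|}}\big)\md y .
\]
Each $h_n(\Pi_S)$ equals one of these countably many variables. Since the densities are positive, $H_U>0$ exactly when $\bbP(\Pi_S\in A\mid X_i,\ i\notin U)>0$. If $P_S(A)=0$, then almost surely all $H_U$ vanish, and so $P_S(A^*)=0$. If $P_S(A)>0$, then all $H_U$ are positive almost surely on $\{\Pi_S\in A\}$, and so $P_S(A^*)=1$. Thus $P_S(A)=0<P_T(A)$ implies $P_S\perp P_T$, as claimed.

Suppose now that $\Pi$ is not rigid. By Theorem~\ref{thm:main} and the preceding argument, $P_i$ is equivalent to $P$ for some $i$. For $j\neq i$, both $P_i$ and $P_j$ arise by adding to $\Pi_{\{i,j\}}$ an independent point with a positive density. Hence every $P_j$ is equivalent to $P$.

Let $P(A)=0$, and let $A^-$ be the set of $\xi$ such that $\xi-\delta_y\in A$ for some atom $y$ of $\xi$. Then $P(A^-)\le\sum_jP_j(A)=0$, which gives deletion tolerance. If $P_S\ll P$ and $j\notin S$, then also $P_{S\cup\{j\}}(A)\le P_S(A^-)=0$. By induction every $P_S$ is absolutely continuous with respect to $P$, and hence equivalent to it. Finally, for an independent uniform point $U$, the laws satisfy
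\[
\Pi+\delta_U\ \ll\ \Pi_{\{i\}}+\delta_U\ \ll\ \Pi_{\{i\}}+\delta_{X_i}=\Pi ,
\]
which gives insertion tolerance.
\end{proof}

From now on $I=\bbZ^d$ and $X_x=x+Y_x$.

\begin{proof}[Proof of Proposition~\ref{prop:hell}]
Suppose that $\Pi$ is not rigid. By Corollary~\ref{cor:conj}, $P$ and $P_0$ are not singular. Take a maximal coupling of these laws, and sample the labels of each configuration from their conditional law. This gives two copies $(X_x)$ and $(X'_x)$ of the labelled process such that
\[
\sum_x\delta_{X_x}=\sum_{x\ne0}\delta_{X'_x}
\]
with some probability $\delta>0$. On this event there is a bijection $\pi:\bbZ^d\to\bbZ^d\setminus\{0\}$ with $X_x=X'_{\pi(x)}$ for all $x$. The sites $x_r=\pi^r(0)$ are distinct, because $\pi$ is injective and omits $0$.

Now fix distinct sites $0=x_0,x_1,\dots,x_n$. The vectors $(X_{x_r})_{r<n}$ and $(X'_{x_{r+1}})_{r<n}$ both have product laws. Under any coupling, the probability that they agree is at most their Hellinger affinity, which is $\prod_{r<n}\rho(x_{r+1}-x_r)$. A union bound over the sites gives $\delta\le\big(\sum_{v\ne0}\rho(v)\big)^n$ for every $n$. This is impossible if the sum is less than one.
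\end{proof}

The next lemma is our tool for proving non-rigidity. Let $\gamma=(x_n)_{n\ge0}$ be a random sequence of distinct sites with $x_0=0$, and let $(z_n)_{n\ge0}$ be random points in $\bbR^d$. The pair is taken independent of $X=(X_x)$. Define two labelled families by attaching $z_n$ to either end of the $n$th step:
\begin{itemize}
\item $X^+$ is obtained from $X$ by replacing $X_{x_n}$ with $z_n$, for all $n\ge 0$;
\item $X^-$ is obtained from $X$ by replacing $X_{x_{n+1}}$ with $z_n$, for all $n\ge 0$.
\end{itemize}
Let $X^{\pm,N}$ be the families in which only the replacements with $n<t_N$ are made. Here $t_N$ may depend on $\gamma$, and $t_N\to\infty$.

\begin{Lemma}\label{lem:path}
Suppose that, given $\gamma$, the family $X^{\pm,N}$ has a density $G^{\pm,N}_\gamma$ with respect to the law of $X$. Let $\gamma'$ be an independent copy of $\gamma$, and let $\langle\cdot,\cdot\rangle$ be the $L_2$ inner product under the law of $X$. If
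\[
\sup_N\bbE\,\langle G^{\pm,N}_\gamma,G^{\pm,N}_{\gamma'}\rangle<\infty
\]
for both signs, then $P$ and $P_0$ are not singular.
\end{Lemma}

\begin{proof}
The expectation in the hypothesis is the squared $L_2$ norm of the unconditional density of $X^{\pm,N}$. Let $A$ be an event that depends on finitely many labels. On these labels, $X^{\pm,N}$ eventually agrees with $X^\pm$. The Cauchy--Schwarz inequality therefore gives
\[
\bbP(X^\pm\in A)\le C\,\bbP(X\in A)^{1/2}.
\]
Such events form a generating algebra, so the bound extends to all measurable $A$. Hence the laws of $X^+$ and $X^-$ are absolutely continuous with respect to that of $X$. By construction,
\[
\sum_x\delta_{X^+_x}=\sum_{x\ne0}\delta_{X^-_x}.
\]
The law of this configuration is thus absolutely continuous with respect to both $P$ and $P_0$.
\end{proof}

\subsection{Gaussian perturbations}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
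Displacing every point by an independent $\pN(0,s^2I)$ vector maps the laws $P$ and $P_0$ at variance $\sigma^2$ to the same laws at variance $\sigma^2+s^2$. So $P$ and $P_0$ are non-singular for all $\sigma>\sigma_c$. They are singular for $\sigma<\sigma_c$ by definition. The result now follows from Corollaries~\ref{cor:conj} and~\ref{cor:dich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:highd}]
Fix $\eta\in(0,1)$. If $2dq=(1-\eta)\log2$, then the left side of \eqref{eq:theta} tends to $2^{1-\eta}$, and so $\Pi$ is rigid for large $d$. Since $q$ increases with $\sigma$, Corollary~\ref{cor:gauss} shows that it remains to prove non-singularity of $P$ and $P_0$ for large $d$ when
\begin{equation}\label{eq:q}
2dq=(1+\eta)\log2 .
\end{equation}
Under \eqref{eq:q} we have $\sigma^{-2}\sim8\log d$. Set
\[
m=\lfloor(\log d)^{1/5}\rfloor,\qquad d_1=\lfloor d/m\rfloor,\qquad d_2=d-d_1 .
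\]
Below, $d$ is sufficiently large, and $c,C>0$ are constants that do not depend on $d$. We call the first $d_1$ coordinates \emph{forward} and the other $d_2$ \emph{transverse}.

\medskip\noindent\emph{Step 1: the path.}
A \emph{segment} is specified by a set of $m$ transverse coordinates, a sign $s_k\in\{-1,1\}$ for each of them, and an ordered partition of the set into nonempty groups. The segment takes one step for each group, in the given order, and this step is the sum of $s_ke_k$ over the group.

The number $a_m$ of ordered partitions of an $m$-set has exponential generating function $1/(2-e^z)$ and satisfies $a_m\sim m!/\{2(\log2)^{m+1}\}$ \citep{FS09}. The number of segments is $M=\binom{d_2}{m}2^ma_m$. Since $d_2-m\ge d(1-2/m)$, we obtain
\begin{equation}\label{eq:count}
Mq^m\ge c\Big(\frac{2(d_2-m)q}{\log2}\Big)^m\ge c\,(1+\eta)^m ,
\end{equation}
where the value of $c$ may change between the two inequalities.

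A \emph{block} is a uniformly chosen segment followed by a \emph{forward step} $e_k$, where $k$ is independent of the segment and uniform on $\{1,\dots,d_1\}$. Let $\gamma$ start at the origin and consist of independent blocks, numbered $0,1,2,\dots$. Let $t_N$ be the number of steps in the first $N$ blocks.

Define the \emph{level} of a site as the sum of its forward coordinates. All sites of the $n$th segment have level $n$. They are distinct, because the segment changes each coordinate at most once. Hence $\gamma$ is self-avoiding.

\medskip\noindent\emph{Step 2: the points.}
For a step from $x$ to $x+v$, define the associated point $z$ coordinatewise by
\[
z_k=\begin{cases}x_k+v_k(\tfrac12+U_k),&v_k\ne0,\\ x_k+\text{an independent }\pN(0,\sigma^2)\text{ variable},&v_k=0.\end{cases}
\]
Each segment involves $m$ variables $U_k$. We take them to be independent $\pN(0,\sigma^2)$ variables, conditioned on belonging to
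\[
A_m=\Big\{u\in\bbR^m:\ \max_k|u_k|\le m\sigma,\ \ \Big|\sum_ku_k\Big|\le\sigma^2\Big\}.
\]
A forward step involves one such variable, which we condition on $A_1$. These choices are independent for different segments and forward steps. The probability $c_m$ of $A_m$ before conditioning satisfies
\[
c_m\ge\bbP\big(|\pN(0,1)|\le\sigma/\sqrt m\big)-2me^{-m^2/2}\ge\frac{\sigma}{2\sqrt m},
\]
and likewise $c_1\ge\sigma/2$.

Write $Y_{x,k}$ for the $k$th coordinate of $Y_x$. In $X^+$, a step from $x$ to $x+v$ replaces $Y_{x,k}$ by $v_k(\frac12+U_k)$ for each $k$ with $v_k\neq0$. In $X^-$, it replaces $Y_{x+v,k}$ by $-v_k(\frac12-U_k)$. All other coordinates keep their law. Since $A_m=-A_m$, the two cases have the same form, and the rest of the proof applies to either.

Thus a segment alters a set $V$ of $m$ variables $Y_{x,k}$. With $u_k=\pm Y_{x,k}-\frac12$ for the appropriate signs, the Cameron--Martin formula gives their density relative to the original law as
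\begin{equation}\label{eq:G}
G=c_m^{-1}\,\one_{A_m}(u)\,q^{-m}\exp\Big(\frac1{2\sigma^2}\sum_ku_k\Big)\le2c_m^{-1}q^{-m}.
\end{equation}
In the same way, the relative density for a forward step is at most $b:=4/(\sigma q)$. For a subset $J\subset V$, we integrate out the other variables and keep only the constraints $|u_k|\le m\sigma$ on $J$. This bounds the marginal relative density by
\begin{equation}\label{eq:marg}
g_J\le\Lambda_0\,q^{-|J|},\qquad\Lambda_0:=c_m^{-1}e^{m^2/(2\sigma)}=d^{o(1)}.
\end{equation}
The last equality holds because $m^2/\sigma=O((\log d)^{9/10})$.

\medskip\noindent\emph{Step 3: the overlap of two segments.}
Consider two independent uniform segments, started at arbitrary fixed sites. Let $G,G'$ be their densities and $V,V'$ their sets of variables. Put $J=V\cap V'$ and $K=\langle G,G'\rangle$. The variables $Y_{x,k}$ are independent under the original law. Hence $K=1$ if $J$ is empty, and in general
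\[
K=\langle g_J,g'_J\rangle\le\Lambda_0q^{-|J|}.
\]
The size of $J$ is at most the number of coordinates used by both segments. Any given $j$ coordinates are all used by the second segment with probability at most $(m/d_2)^j$. Therefore, uniformly in the starting sites,
\begin{equation}\label{eq:EK}
\bbE K\le\Lambda_0\sum_{j=0}^m\binom mj\Big(\frac m{d_2q}\Big)^j=\Lambda_0\Big(1+\frac m{d_2q}\Big)^m=:\Lambda=d^{o(1)}.
\end{equation}

We need a better bound on the event $E$ that the two segments end at the same site. Suppose first that $|J|=m$, so that $V=V'$. If the signs differ for some variable, then $G$ and $G'$ have disjoint supports, because $m\sigma<1/2$, and so $K=0$. If all signs agree, then the segments have the same directed edges and hence coincide. This has probability at most $1/M$, and $K$ is then bounded by the right side of \eqref{eq:G}.

Suppose next that $|J|\le m-1$. Given the first segment, the event $E$ prescribes the displacement of the second, and thereby its coordinates and signs. This has probability at most $\{2^m\binom{d_2}m\}^{-1}\le(m/d_2)^m$. Combining the two cases with \eqref{eq:count}, we get
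\begin{equation}\label{eq:EKE}
\bbE[K;E]\le\frac2{c_mMq^m}+\Lambda_0\,q\Big(\frac m{d_2q}\Big)^m\le\frac{C\sqrt m}{\sigma}(1+\eta)^{-m}+d^{-1+o(1)},
\end{equation}
again uniformly in the starting sites.

\medskip\noindent\emph{Step 4: returns of the forward walks.}
Take two independent paths whose starting sites have the same forward coordinates. Let $\theta\ge1$ be the first positive number of blocks after which their forward coordinates agree again, with $\theta=\infty$ if this never happens. We claim that
\begin{equation}\label{eq:return}
\bbP(\theta<\infty)\le4/d_1 .
\end{equation}
Let $\pi_n$ be the largest point probability of the sum of $n$ forward steps, so that $\bbP(\theta<\infty)\le\sum_{n\ge1}\pi_n$. The sequence $\pi_n$ is nonincreasing, with $\pi_1=1/d_1$ and $\pi_2=2/d_1^2$. By Stirling's bounds,
\[
\pi_{jd_1}=\frac{(jd_1)!}{(j!)^{d_1}\,d_1^{\,jd_1}}\le e\sqrt{jd_1}\,(2\pi j)^{-d_1/2},\qquad j\ge1 .
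\]
The terms with $n<d_1$ therefore sum to at most $3/d_1$. The others sum to at most $d_1\sum_{j\ge1}\pi_{jd_1}$, which is exponentially small in $d_1$. This proves \eqref{eq:return}.

\medskip\noindent\emph{Step 5: the second moment.}
Segments alter only transverse variables, and forward steps alter only forward variables. Segments with different block numbers act at different levels, and so do forward steps with different block numbers. It follows that
\[
\langle G_\gamma^{\pm,N},G_{\gamma'}^{\pm,N}\rangle=\prod_{n<N}K_nF_n ,
\]
where $K_n$ is the overlap of the two $n$th segments and $F_n$ is the overlap of the two $n$th forward steps. We have $F_n=1$ unless these forward steps are the same edge, in which case $F_n\le b$. In particular, $K_n=F_n=1$ if the paths start block $n$ with different forward coordinates.

Consider any two starting sites with equal forward coordinates. The first forward steps are the same edge only if $E$ occurs and the same direction is chosen. The directions are independent of the segments, and they agree with probability $1/d_1$. Also, $b/d_1\le Cm/\sigma$ by \eqref{eq:q}. Using \eqref{eq:EK}--\eqref{eq:return}, we find
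\begin{align*}
\bbE[K_0F_0;\,\theta<\infty]&\le\bbE[K_0]\,\bbP(\theta<\infty)+\frac b{d_1}\,\bbE[K_0;E]\\
&\le d^{-1+o(1)}+\frac{Cm^{3/2}}{\sigma^2}(1+\eta)^{-m}.
\end{align*}
The right side tends to zero, because $(1+\eta)^{m}$ grows faster than every power of $\log d$. So, for large $d$ and uniformly in the starting sites,
\[
\bbE[K_0F_0;\,\theta<\infty]\le\tfrac12,\qquad\bbE[K_0F_0]\le\Lambda+\frac b{d_1}\,\bbE[K_0;E]\le\Lambda+1 .
\]

Let $v_N$ be the supremum of $\bbE\prod_{n<N}K_nF_n$ over all such pairs of starting sites, with $v_0=1$. The factors with $1\le n<\theta$ equal one. The Markov property after $\theta$ blocks thus gives
\[
v_N\le\bbE[K_0F_0;\,\theta\ge N]+\bbE[K_0F_0\,v_{N-\theta};\,\theta<N]\le\Lambda+1+\tfrac12\max_{n<N}v_n .
\]
By induction, $v_N\le2(\Lambda+1)$ for all $N$. Lemma~\ref{lem:path} now shows that $P$ and $P_0$ are not singular. Since $\eta$ was arbitrary, the theorem follows.
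\end{proof}

\subsection{Heavy-tailed perturbations}

\begin{proof}[Proof of Proposition~\ref{prop:tails}]
For (i), note that $\int\sqrt p<\infty$, because $(d+\alpha)/2>d$. For every $y$, at least one of $|y|$ and $|y-v/\varepsilon|$ is at least $|v|/(2\varepsilon)$. The affinity for the perturbation $\varepsilon Y$ therefore satisfies
\[
\rho(v)=\int\sqrt{p(y)\,p(y-v/\varepsilon)}\md y\le C'(\varepsilon/|v|)^{(d+\alpha)/2}.
\]
The sum over $v\ne0$ is less than one for small $\varepsilon$, and Proposition~\ref{prop:hell} applies.

For (ii), the hypothesis is invariant under scaling, so we may take $\varepsilon=1$. Let $R$ be an integer such that the lower bound on $p$ holds for $|y|\ge R$, and let $Q_n=[R2^n,R2^{n+1})^d$. Put $x_0=0$. Choose $x_n$ uniformly in $\bbZ^d\cap Q_n$ for $n\ge1$, and $z_n$ uniformly in $-Q_n$ for $n\ge0$, all independently. The sites $x_n$ are distinct, since the boxes are disjoint.

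Both $|z_n-x_n|$ and $|z_n-x_{n+1}|$ lie between $R2^n$ and a constant multiple of $R2^n$. Hence, given the path, the density of $z_n$ relative to the law of $X_{x_n}$ or of $X_{x_{n+1}}$ is at most $C2^{n\alpha}$. Two independent paths can share a site only at the same index. They do so at index $n$ with probability at most $2^{-nd}$, independently for different $n$. With $t_N=N$, the expectations in Lemma~\ref{lem:path} are therefore bounded by
\[
\prod_{n\ge0}\big(1+C2^{n(\alpha-d)}\big)<\infty .
\]
Thus $P$ and $P_0$ are not singular, and Corollary~\ref{cor:conj} shows that the process is not rigid.
\end{proof}

\end{document}
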